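\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\str}{\operatorname{str}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}

\title[The Thurston norm in polynomial time]{Hyperbolic structures, linear programming \\ and the Thurston norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Thurston norm of a homology class in a hyperbolic 3-manifold can be computed in polynomial time from a geodesic triangulation. In particular, so can the genus of a hyperbolic knot. When the triangulation is ideal, only its combinatorics need be supplied. The running time is polynomial in the size of the triangulation and in the value of the norm. The algorithm does not search for a surface. It rounds the optimum of a linear program whose variables are geodesic triangles of logarithmic diameter.
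\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{Sec:Intro}

The Thurston norm $x(\phi)$ of a second homology class $\phi$ in a 3-manifold measures the complexity of the simplest surface representing it \cite{Thurston:Norm}. For a knot exterior it records the genus of the knot, so computing it is a refinement of unknot recognition. Can this be done in polynomial time? We show that it can, once the manifold has been put into hyperbolic form.

An ideal triangulation of a cusped hyperbolic 3-manifold is \emph{geometric} if it is realised by positively oriented ideal tetrahedra in the complete hyperbolic structure. These are the triangulations with which hyperbolic manifolds are usually handled in practice.

\begin{theorem}
\label{Thm:Ideal}
There is an algorithm that takes, as its input, the combinatorial data of a geometric ideal triangulation $\calT$ of an orientable cusped hyperbolic 3-manifold, and an integral 2-cycle made from its faces, representing a class $\phi$. It outputs $x(\phi)$. Its running time is bounded by a universal polynomial in the number of tetrahedra, the number of digits of the cycle, $\log(\pi/\theta)$ and $x(\phi)$. Here, $\theta$ is the smallest dihedral angle of $\calT$.
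\end{theorem}

The hyperbolic structure is not part of the input, and the dihedral angles may be exponentially small. The most familiar case is the following.

\begin{corollary}
\label{Cor:Genus}
Let $K$ be a hyperbolic knot in the 3-sphere with crossing number $c$. Given a geometric ideal triangulation of its complement, with $t$ tetrahedra and smallest angle $\theta$, the genus of $K$ can be computed in time polynomial in $t$, $\log(\pi/\theta)$ and $c$.
\end{corollary}

As far as we know, this is the first polynomial-time algorithm that passes from the hyperbolic structure of a knot complement to the genus. Slower algorithms have a long history. Normal surfaces were used for the genus by Schubert \cite{Schubert}, and for the norm by Tollefson and Wang \cite{TollefsonWang}, by Cooper and Tillmann \cite{CooperTillmann} and, in ideal triangulations, by Cooper, Tillmann and Worden \cite{CTW}. These methods enumerate vertex or fundamental surfaces, of which there may be exponentially many. The genus can also be read from knot Floer homology \cite{OzsvathSzabo}, but no polynomial-time algorithm for that invariant is known.

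Hierarchies provide another approach. Lackenby \cite{Lackenby:Certification} used them to show that the value of the Thurston norm can be certified in polynomial time, but the certificate has to be guessed. His recent algorithm for incompressibility \cite{Lackenby:Hierarchies} builds a hierarchy without enumerating normal surfaces. However, the bound given there on its number of iterations is exponential in the length of the hierarchy.

Closest in spirit to Corollary \ref{Cor:Genus} is the conjecture of Dunfield, Friedl and Jackson \cite{DFJ} that the genus of a hyperbolic knot is determined by the degree of the torsion polynomial of its holonomy representation. Agol and Dunfield \cite{AgolDunfield} proved this for a large family of knots. Our method is different, and it depends on no conjecture.

Theorem \ref{Thm:Ideal} follows from a result about all orientable hyperbolic 3-manifolds of finite volume, closed or cusped. Each of these has a \emph{geodesic triangulation}, in which both finite and ideal vertices are allowed. Its \emph{size}, defined in Section \ref{Sec:Triangulations}, bounds the number of tetrahedra and the number of digits before the binary point in the gluing matrices.

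\begin{theorem}
\label{Thm:Main}
There is an algorithm that takes, as its input, a geodesic triangulation of size $N$ of an orientable finite-volume hyperbolic 3-manifold, an integral 2-cycle made from its faces representing a class $\phi$, and a rational number $\eps \in (0,1]$. It outputs a rational number $y$ such that
$$x(\phi) \leq y \leq (1+\eps)\, x(\phi).$$
Its running time is bounded by a universal polynomial in $N$, $1/\eps$ and the number of digits of the cycle and of $\eps$.
\end{theorem}

There is no hypothesis on the injectivity radius or on the first Betti number. Since $x(\phi)$ is an integer, we obtain its exact value.

\begin{corollary}
\label{Cor:Exact}
From the same triangulation and cycle, $x(\phi)$ can be computed in time polynomial in $N$, $x(\phi)$ and the number of digits of the cycle.
\end{corollary}

The approximating function $y$ is the optimum of a linear program whose data depend linearly on the cycle. This allows us to treat many classes at once.

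\begin{theorem}
\label{Thm:ManyClasses}
Fix a positive integer $b$. Suppose that we are given a geodesic triangulation of size $N$, and integral 2-cycles representing classes $\phi_0, \dots, \phi_b$.
\begin{enumerate}
\item Given an integer $k \geq 0$, one can decide whether $\phi_0 + \ZZ\phi_1 + \dots + \ZZ\phi_b$ contains a class with norm at most $k$, in time polynomial in $N$, $k$ and the number of digits of the cycles.
\item If $\phi_1, \dots, \phi_b$ is a basis for the integral second homology, then the unit ball of the Thurston norm can be computed in time polynomial in $N$, $\max_i x(\phi_i)$ and the number of digits of the cycles.
\end{enumerate}
\end{theorem}

Agol, Hass and Thurston \cite{AHT} showed that bounding the genus of a knot in an arbitrary 3-manifold is NP-complete. By (1), the problem can be solved in polynomial time when the first Betti number is bounded, the genus bound is written in unary, and the knot complement comes with a geodesic triangulation.

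These results fall short of a polynomial-time algorithm for the Thurston norm of an arbitrary triangulated 3-manifold, in two ways. First, we do not show how to convert an arbitrary triangulation or knot diagram into a geodesic triangulation. In particular, we prove nothing new about unknot recognition. Second, the exact algorithm is polynomial in $x(\phi)$ rather than in $\log x(\phi)$. This is harmless for a knot given by a diagram, but the norm of a primitive class can be exponential in the volume \cite{BrockDunfield}. We also note that the output is a number, not an embedded surface, and that the degrees of our polynomials are large.

The proof draws on three earlier ideas. Gabai \cite{Gabai} showed that the Thurston norm is unchanged if singular surfaces are allowed, which turns it into an $\ell^1$ minimisation problem in infinitely many variables. Calegari \cite{Calegari} reduced the analogous problem in a free group, the computation of stable commutator length, to a finite linear program. Gromov and Thurston \cite{Gromov, Thurston:Notes} showed that efficient cycles on a hyperbolic surface are made from large triangles. Our observation is that triangles of diameter $O(\log (1/\eps))$ give relative error $\eps$, for every surface in every hyperbolic 3-manifold. There are only polynomially many such triangles to consider, provided that those lying deep in the thin part are ignored. They can be ignored because the components of the thin part have abelian fundamental groups.

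The paper is organised as follows. In Section \ref{Sec:Norms}, we recall the results that we need about the Thurston and Gromov norms. In Section \ref{Sec:Efficient}, we construct efficient cycles from triangles of bounded diameter. In Section \ref{Sec:Triangulations}, we define geodesic triangulations and estimate how many tetrahedra can meet a ball. This is used in Section \ref{Sec:Complex} to build a chain complex of polynomial dimension. The algorithm is given in Section \ref{Sec:Algorithm}, and its running time is analysed in Section \ref{Sec:Steps}. In Section \ref{Sec:Ideal}, we deal with ideal triangulations, and in Section \ref{Sec:ManyClasses}, we prove Theorem \ref{Thm:ManyClasses}.

\section{The Thurston norm and the Gromov norm}
\label{Sec:Norms}

Throughout, $M = \HH^3/\Gamma$ is a complete connected orientable hyperbolic 3-manifold of finite volume. It is the interior of a compact manifold $\overline M$. Chains and homology have real coefficients unless otherwise stated.

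A \emph{cusp neighbourhood} $U$ is a union of disjoint open horoball quotients, one for each cusp. It is empty when $M$ is closed. We identify $H_2(\overline M, \partial \overline M)$ with $H_2(M,U)$. A locally finite 2-cycle in $M$ determines an element of this group, by discarding the simplices that lie in $U$.

\begin{definition}
For a compact oriented surface $S$, let $\chi_-(S)$ be the sum of $\max\{0, -\chi(F)\}$ over its components $F$. The \emph{Thurston norm} $x(\phi)$ of an integral class $\phi \in H_2(\overline M, \partial \overline M)$ is the least value of $\chi_-(S)$ for a properly embedded oriented surface $S$ representing $\phi$.

The norm $\|c\|$ of a singular chain $c$ is the sum of the absolute values of its coefficients. The \emph{Gromov norm} $\|\phi\|$ of a class in the homology of a pair of spaces is the infimum of $\|c\|$ over the relative cycles $c$ representing it.
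\end{definition}

The following is part of \cite[Corollary 6.18]{Gabai}.

\begin{theorem}[Gabai]
\label{Thm:Gabai}
For every integral class $\phi \in H_2(\overline M, \partial \overline M)$, we have $\|\phi\| = 2x(\phi)$.
\end{theorem}

For $p \in \HH^3$, let
$$\iota(p) = \min \{ d(p, \gamma p) : \gamma \in \Gamma, \ \gamma \neq 1 \}.$$
This descends to a function on $M$. By the Margulis lemma, there is a universal rational constant $\mu \in (0,1]$ such that the \emph{thin part}
$$Y = \{ p \in M : \iota(p) < \mu \}$$
is a union of a cusp neighbourhood and finitely many open solid tori, with disjoint closures. Each component of the inverse image of $Y$ in $\HH^3$ has abelian stabiliser.

We will need to know that a relative cycle cannot be made more efficient by allowing it to have boundary in $Y$. This rests on the following result, which goes back to Gromov \cite{Gromov} and is Theorem 2 of \cite{BBFIPP}.

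\begin{theorem}
\label{Thm:Amenable}
Let $(X,A)$ be a pair of countable CW complexes such that each component of $A$ has amenable fundamental group. Then the map on bounded cohomology $H^2_b(X,A) \rightarrow H^2_b(X)$ is an isometric isomorphism.
\end{theorem}

\begin{proposition}[The thin part can be ignored]
\label{Prop:Lower}
Let $U \subset Y$ be a cusp neighbourhood, and let $\phi \in H_2(M,U)$ be an integral class. Any relative cycle $c$ that represents the image of $\phi$ in $H_2(M,Y)$ satisfies $\|c\| \geq 2x(\phi)$.
\end{proposition}

\begin{proof}
The pairs $(M,U)$ and $(M,Y)$ are homotopy equivalent to finite CW pairs, and Theorem \ref{Thm:Amenable} applies to both. So in the sequence
$$H^2_b(M,Y) \rightarrow H^2_b(M,U) \rightarrow H^2_b(M),$$
the second map and the composition are isometric isomorphisms. Hence so is the first map. By the Hahn--Banach theorem, the Gromov norm of a class is its largest pairing with a bounded cohomology class of norm at most $1$. Therefore $\phi$ and its image in $H_2(M,Y)$ have the same Gromov norm, which is $2x(\phi)$ by Theorem \ref{Thm:Gabai}.
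\end{proof}

For the opposite inequality, we use pleated surfaces.

\begin{proposition}[Pleated representatives]
\label{Prop:Pleated}
Let $\phi$ be a non-zero integral class. There is an oriented complete hyperbolic surface $S$, possibly disconnected, with area $2\pi x(\phi)$, and a proper 1-Lipschitz map $f \colon S \rightarrow M$ that represents $\phi$.
\end{proposition}

\begin{proof}
Take an incompressible norm-minimising surface for $\phi$. Since $M$ is hyperbolic, its components with non-negative Euler characteristic are homologically trivial, and we discard them. The remaining components are $\pi_1$-injective. They are also boundary-incompressible, because $\partial \overline M$ consists of tori. The interior of such a surface is properly homotopic to a pleated surface \cite[Section 8.8]{Thurston:Notes}. (When there is boundary, one straightens an ideal triangulation. For a closed component, one first spins a triangulation about a simple closed curve that is not parabolic.) A pleated map is 1-Lipschitz for a complete hyperbolic metric on its domain, and the area is given by the Gauss--Bonnet theorem.
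\end{proof}

Finally, we fix notation for straight simplices. Given points $p_0, \dots, p_k$ in the hyperboloid model of $\HH^2$ or $\HH^3$, let $\langle p_0, \dots, p_k \rangle$ be the radial projection to the hyperboloid of the affine simplex that they span. Set
$$\str(p_0, \dots, p_k) = \frac{1}{(k+1)!} \sum_\tau \operatorname{sign}(\tau) \, \langle p_{\tau(0)}, \dots, p_{\tau(k)} \rangle,$$
where $\tau$ runs over all permutations. This chain has norm at most $1$ and is alternating in the $p_i$. The operator $\str$ commutes with isometries and with the boundary map. The image of $\str(p_0, \dots, p_k)$ lies in the convex hull of the $p_i$, which has the same diameter as $\{p_0, \dots, p_k\}$.

\section{Efficient cycles with short edges}
\label{Sec:Efficient}

\begin{definition}
A singular simplex in $M$ is \emph{$\ell$-short} if its lifts to $\HH^3$ have diameter at most $2\ell$. A chain is \emph{$\ell$-short} if all its simplices are.
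\end{definition}

\begin{lemma}[Short chains compute homology]
\label{Lem:Short}
If two $\ell$-short relative cycles are homologous in $(M,U)$, then their difference is the boundary of an $\ell$-short chain, modulo chains in $U$.
\end{lemma}

\begin{proof}
Suppose that the difference $c$ equals $\partial w$ modulo chains in $U$. A sufficiently fine barycentric subdivision of $w$ is $\ell$-short, and its boundary is the corresponding subdivision of $c$. The usual chain homotopy between $c$ and its subdivision consists of simplices that factor through the simplices of $c$. So it too is $\ell$-short.
\end{proof}

The next result is the reason that the algorithm runs in polynomial time. The error decays exponentially with $\ell$, at a rate that is independent of $M$ and $\phi$.

\begin{proposition}[Efficient short cycles]
\label{Prop:Upper}
Let $U$ be a cusp neighbourhood, let $\phi \in H_2(M,U)$ be an integral class, and let $\ell > 0$. Then $\phi$ is represented by an $\ell$-short relative cycle $c$ with
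$$\|c\| \leq 2x(\phi) \left( 1 + \frac{1}{\cosh(\ell/2) - 1} \right).$$
\end{proposition}

\begin{proof}
We may assume that $\phi \neq 0$. Let $f \colon S \rightarrow M$ be given by Proposition \ref{Prop:Pleated}. We construct a cycle for each component $F$ of $S$, and then add these together.

The set $F_0 = F \cap f^{-1}(M - U)$ is compact. Let $F_1$ be its closed $2\ell$-neighbourhood in $F$. Only finitely many non-trivial conjugacy classes in $\pi_1(F)$ are represented by loops of length at most $\ell$ based in $F_1$. As $\pi_1(F)$ is residually finite, it has a normal subgroup of some finite index $m$ that contains none of them. Let $F' \rightarrow F$ be the corresponding cover, and let $F_0'$ and $F_1'$ be the inverse images of $F_0$ and $F_1$. The disc of radius $\ell/2$ about any point of $F_1'$ is then embedded in $F'$.

Choose a maximal subset $Z$ of $F'$ whose points are at distance at least $\ell$ from each other. Its inverse image in $\HH^2$ is locally finite, and every point of $\HH^2$ is within distance $\ell$ of it. So its Delaunay tessellation consists of compact convex polygons, each inscribed in a circle of radius at most $\ell$. The covering group permutes these freely, and we subdivide them equivariantly by diagonals. This gives a locally finite decomposition of $F'$ into geodesic triangles with vertices in $Z$, whose lifts have diameter at most $2\ell$.

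Let $\mathcal{A}$ be the set of triangles that meet $F_0'$, and let $v$ be the number of points of $Z$ that are vertices of these triangles. These points lie in $F_1'$. So the open discs of radius $\ell/2$ about them are embedded and disjoint, and hence
$$2\pi v \, (\cosh(\ell/2) - 1) \leq \area(F').$$
For a geodesic triangle, the area plus the angle sum is $\pi$. Summing over $\mathcal{A}$ gives
$$\pi |\mathcal{A}| \leq \area(F') + 2\pi v \leq m \area(F) \left( 1 + \frac{1}{\cosh(\ell/2) - 1} \right).$$

Apply $\str$ to each positively oriented triangle of $F'$, and map the result to $M$. The sum over all triangles is a locally finite cycle representing $m f_\ast[F]$. It is $\ell$-short because $f$ is 1-Lipschitz. The triangles not in $\mathcal{A}$ map into $U$. So we discard them and divide by $m$, to obtain a relative cycle with norm at most $|\mathcal{A}|/m$. The total area of $S$ is $2\pi x(\phi)$, and the required bound follows.
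\end{proof}

\section{Geodesic triangulations}
\label{Sec:Triangulations}

\begin{definition}
\label{Def:Size}
A \emph{geodesic triangulation} of $M$ is a decomposition into finitely many non-degenerate geodesic tetrahedra, glued isometrically along their faces. Vertices may be finite or ideal, and the ideal vertices correspond to the cusps. It is specified by its combinatorics, together with
\begin{enumerate}
\item lifts $\sigma_1, \dots, \sigma_t$ of the tetrahedra to $\HH^3$;
\item for each face of each $\sigma_i$, the element $g \in \Gamma$ such that the tetrahedron on the other side of this face is $g\sigma_j$ for some $j$.
\end{enumerate}
The elements $g$ are the \emph{face pairings}. Let $o$ be the origin of $\HH^3$. The triangulation has \emph{size} $N$ if $t \leq N$, the closed ball $B(o,N)$ meets every edge and contains every finite vertex of each $\sigma_i$, and $d(o,go) \leq N$ for every face pairing $g$.

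We assume that the co-ordinates of the vertices in the Klein model, and the matrix entries of the face pairings, can be obtained to $k$ binary places in time polynomial in $N$ and $k$. Only polynomially many digits will ever be requested, so they could instead be written into the input.
\end{definition}

One obtains such a triangulation by subdividing a Dirichlet domain, for example. The face pairings generate $\Gamma$, and a product of $m$ of them moves $o$ a distance at most $mN$.

A hyperbolic triangle has inradius at most $(\log 3)/2$. Any point of a tetrahedron lies in a triangle spanned by an edge and a point of the opposite edge, and the boundary of that triangle lies in the faces. Hence every point of a geodesic tetrahedron is within distance $\log 3 < 3/2$ of one of its edges.

Our aim in this section is to bound the number of lifted tetrahedra near a given point. We first note that a ball of radius $r$ in $\HH^3$ has volume between $4\pi r^3/3$ and $\pi e^{2r}/2$. So, for $0 < \eta \leq 1$,
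\begin{equation}
\label{Eq:Packing}
\text{an $\eta$-separated subset of a ball of radius $r$ has at most $3e^{2r+1}/\eta^3$ points.}
\end{equation}

\begin{lemma}[The injectivity radius varies slowly]
\label{Lem:Slowly}
Suppose that $0 < \eta \leq 1$, that $\iota(p) \geq \eta$ and that $d(p,q) \leq r$. Then $\iota(q) \geq \eta^3 e^{-2r}/100$.
\end{lemma}

\begin{proof}
Let $\gamma \neq 1$ move $q$ a distance $s \leq 1$. Since $\gamma$ has infinite order, the points $\gamma^k p$, for integers $0 \leq k \leq 1/s$, are $\eta$-separated. They lie in $B(q, r+1)$. So by (\ref{Eq:Packing}), $1/s \leq 3e^{2r+3}/\eta^3 \leq 100 e^{2r}/\eta^3$.
\end{proof}

\begin{lemma}[Edges enter the cusps quickly]
\label{Lem:Cusps}
Let $q$ lie on an edge of some $\sigma_i$, and suppose that $d(o,q) \geq 6N^2 + s$, where $s \geq 0$. Then $\iota(q) \leq e^{-s}$.
\end{lemma}

\begin{proof}
Since $q$ is outside $B(o,N)$, it lies on the ray running from a point $q_0 \in B(o,N)$ of this edge to an ideal vertex $\xi$. The link of the corresponding cusp is a torus with at most $4t$ triangles. So its dual graph contains an essential loop of length less than $8t$, based at the corner of $\sigma_i$ at $\xi$. This gives a parabolic element $\gamma$ fixing $\xi$, with $d(o, \gamma o) \leq 8N^2$. Hence $d(q_0, \gamma q_0) \leq 10N^2$. Along a ray to the fixed point of a parabolic element,
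$$\sinh(d(q,\gamma q)/2) = e^{-d(q_0,q)} \sinh(d(q_0,\gamma q_0)/2).$$
Therefore $d(q, \gamma q) \leq \exp(5N^2 - d(q_0,q)) \leq \exp(6N^2 - d(o,q))$.
\end{proof}

\begin{lemma}[Counting tetrahedra]
\label{Lem:Count}
Suppose that $0 < \eta \leq 1$ and $\iota(p) \geq \eta$. The number of lifted tetrahedra that meet $B(p,r)$ is at most
$$C N \big(N^2 + r + \log(1/\eta)\big) \, e^{2r} \eta^{-3},$$
where $C$ is an explicit universal constant.
\end{lemma}

\begin{proof}
Suppose that $\gamma\sigma_i$ meets $B(p,r)$. Then $\gamma^{-1}p$ is within distance $r+2$ of a point $q$ on an edge of $\sigma_i$. By Lemma \ref{Lem:Slowly}, $\iota(q) \geq \eta^3 e^{-2r-4}/100$. So by Lemma \ref{Lem:Cusps}, $q$ lies in $B(o,R)$, where
$$R = 6N^2 + 2r + 4 + \log(100/\eta^3).$$
The edges of $\sigma_i$ meet this ball in six segments, each with length at most $2R$. Thus, for fixed $i$, the points $\gamma^{-1}p$ lie in a union of at most $6(2R+2)$ balls of radius $r+3$. They are $\eta$-separated, so (\ref{Eq:Packing}) bounds their number. Now sum over $i$.
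\end{proof}

Note that the bound does not involve the dihedral angles. We also need to be able to calculate in $\Gamma$.

\begin{lemma}[{\sc Word problem}]
\label{Lem:Word}
Given a word of length $m$ in the face pairings, one can decide whether it is trivial in $\Gamma$, in time polynomial in $N$ and $m$.
\end{lemma}

\begin{proof}
Suppose that $B(o,N)$ lay in the inverse image of $Y$. It would then lie in a single component, which would be preserved by every face pairing. But $\Gamma$ is not abelian. So $B(o,N)$ contains a point where $\iota \geq \mu$, and Lemma \ref{Lem:Slowly} gives $\iota(o) \geq \mu^3 e^{-2N}/100$. Hence it suffices to compute the image of $o$ under the word, with error less than a third of this number. The matrices that arise have entries of size $2^{O(mN)}$, so polynomially many digits are enough.
\end{proof}

In the same way, the distance between two points within polynomial distance of $o$, or from such a point to an edge, can be approximated in polynomial time. We will never need to decide an inequality between distances exactly. Every test below has a margin of error.

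\begin{definition}
\label{Def:Marked}
We choose \emph{marked points} on the edges of the triangulation, as follows. An edge with two finite endpoints and length $\lambda$ is divided into $m$ equal parts, where $\lambda \leq m \leq \lambda + 2$, and the division points and endpoints are marked. On an edge with one ideal endpoint, we mark the points at integer distance from the finite endpoint. On an edge with two ideal endpoints, we choose a lift that is an edge of some $\sigma_i$, and mark the points at integer distance from its closest point to $o$.

Let $V \subset \HH^3$ be the set of all lifts of marked points. We also refer to these as marked points.
\end{definition}

Every point of $\HH^3$ is within distance $2$ of $V$. Fix a set $V_0$ of orbit representatives for $V$, lying on the edges of $\sigma_1, \dots, \sigma_t$. An element of $V$ is stored as a word in the face pairings together with an element of $V_0$. Each marked point on an edge of $\sigma_i$ can be put into this form using a word of length $O(N)$, by walking through the tetrahedra around the relevant edge or vertex. By Lemma \ref{Lem:Word}, we can decide whether two stored points are equal, and whether two stored tuples lie in the same $\Gamma$-orbit.

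\section{A chain complex of polynomial dimension}
\label{Sec:Complex}

Given $\eps \in (0,1]$, we fix three constants. Let $\ell$ be an integer with
$$2\log(2 + 2/\eps) \leq \ell \leq 2\log(2 + 2/\eps) + 2.$$
Then $\ell \geq 3$ and $\cosh(\ell/2) - 1 \geq 1/\eps$. Let
$$L = 2\ell + 4, \qquad \eta = \mu^3 \, 9^{-(L+1)}/100.$$
Both $e^L$ and $1/\eta$ are bounded by polynomials in $1/\eps$. Since $9 > e^2$, Lemma \ref{Lem:Slowly} gives the following.
\begin{equation}
\label{Eq:Deep}
\text{If $\iota(v) < \eta$, then $B(v, L+1)$ projects into $Y$.}
\end{equation}

A point near a very short geodesic may have exponentially many marked points close to it. The next procedure avoids such points by abandoning any search that takes too long.

\begin{proposition}[{\sc Find active points}]
\label{Prop:Active}
There is an algorithm, running in time polynomial in $N$ and $1/\eps$, that selects a finite subset of $V_0$. The points in the orbits of this subset are called \emph{active}. It has the following properties.
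\begin{enumerate}
\item Every $v \in V$ with $\iota(v) \geq \eta$ is active.
\item For each active $v \in V_0$, the algorithm outputs a list of marked points that includes all those within distance $L$ of $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:Cusps}, every $v \in V_0$ with $\iota(v) \geq \eta$ lies within distance $6N^2 + \log(1/\eta)$ of $o$. We list a set of \emph{candidates} in $V_0$ that includes all points within this distance of $o$, and none that are more than one unit further away. There are $O(N(N^2+L))$ of them.

For each candidate $v$, we perform a breadth-first search through the lifted tetrahedra. It starts at some $\sigma_i$ containing $v$, and moves from accepted tetrahedra across their faces. Lemma \ref{Lem:Word} is used to recognise tetrahedra that have already been seen. A tetrahedron is accepted if one of its edges is within distance $L+3$ of $v$, and it is rejected if none is within distance $L+4$. Either decision may be made in the remaining cases.

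Let $B$ be the bound in Lemma \ref{Lem:Count} for $r = L+4$. If more than $B$ tetrahedra are accepted, we stop the search. Otherwise, we declare that $v$ is active. By Lemma \ref{Lem:Count}, the search is not stopped when $\iota(v) \geq \eta$, which proves (1).

Suppose that the search is completed. Every tetrahedron meeting the open ball of radius $L+1$ about $v$ has an edge within distance $L+3$ of $v$. Any two such tetrahedra are joined by a chain of such tetrahedra, with consecutive ones sharing a face. So all of them have been found. Each of their edges has $O(L)$ marked points within distance $L+1$ of $v$, and we list these, with the usual margin of error. This proves (2).

The number $B$ is polynomial in $N$ and $1/\eps$, and it bounds the lengths of the words that arise in the search. So the running time is polynomial.
\end{proof}

\begin{definition}
\label{Def:Complex}
A \emph{simplex} is a set of at most four marked points. It is \emph{active} if it contains an active point. We choose a $\Gamma$-invariant collection $\calK$ of active simplices such that
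\begin{enumerate}
\item every active simplex with diameter at most $L$ is in $\calK$;
\item every simplex in $\calK$ has diameter at most $L+1$;
\item every active face of a simplex in $\calK$ is in $\calK$.
\end{enumerate}
For $0 \leq k \leq 3$, let $\calC_k$ be the real vector space spanned by the $\Gamma$-orbits of oriented $k$-simplices of $\calK$, where reversing the orientation changes the sign. The boundary map is the usual one, except that inactive faces are omitted.
\end{definition}

Every face of an inactive simplex is inactive, so $\partial^2 = 0$. As $\Gamma$ is torsion-free, it acts freely on simplices, and $\calC_k$ has one basis element for each orbit. We write $|z|$ for the sum of the absolute values of the coefficients of $z \in \calC_k$.

To construct $\calK$, take each active $v \in V_0$ together with at most three points from its list. Keep those simplices whose diameter, computed with error less than $1/2$, is at most $L + 1/2$. Then add their active faces, and remove repeated orbits. This takes polynomial time.

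We now compare $\calC$ with singular chains, in both directions. Fix a cusp neighbourhood $U \subset Y$ whose inverse image in $\HH^3$ is at distance more than $2$ from every active point. This exists because there are only finitely many active orbits. It is used only in the proofs. Let $C^\ell_\ast(M,U)$ be the complex of $\ell$-short relative singular chains.

\begin{lemma}[Two chain maps]
\label{Lem:Maps}
In degrees at most $3$, there are chain maps
$$C^\ell_\ast(M,U) \xrightarrow{\ \psi \ } \calC_\ast \xrightarrow{\ \str \ } C_\ast(M,Y),$$
neither of which increases norms. If $v_0, v_1, v_2$ are distinct marked points with diameter at most $2\ell$, then $\psi$ sends the projection of $\str(v_0,v_1,v_2)$ to $[v_0,v_1,v_2]$ when this simplex is active, and to zero otherwise.
\end{lemma}

\begin{proof}
The second map sends $[v_0, \dots, v_k]$ to the projection of $\str(v_0, \dots, v_k)$. An inactive point $v$ has $\iota(v) < \eta$. So by (\ref{Eq:Deep}), the convex hull of an inactive simplex with diameter at most $L+1$ projects into $Y$. Hence the faces omitted from the boundary in $\calC$ are zero in $C_\ast(M,Y)$, and we have a chain map.

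Since $\Gamma$ acts freely on $\HH^3$, there is an equivariant function $n \colon \HH^3 \rightarrow V$ that moves points a distance at most $2$ and is the identity on $V$. Given an $\ell$-short singular simplex, choose a lift, with vertices $p_0, \dots, p_k$. The points $n(p_i)$ have diameter at most $2\ell + 4 = L$. Let $\psi$ send the singular simplex to $[n(p_0), \dots, n(p_k)]$, interpreted as zero if the points are not distinct or are all inactive. This commutes with the boundary. It vanishes on simplices in $U$, by the choice of $U$. The remaining claims are immediate.
\end{proof}

It remains to express the given homology class in $\calC$.

\begin{lemma}[{\sc Subdivide the cycle}]
\label{Lem:Reference}
Let $\sum a_\Delta \Delta$ be an integral 2-cycle made from faces of the triangulation, representing $\phi$. One can compute in polynomial time a cycle $z_\phi \in \calC_2$, depending linearly on the $a_\Delta$, such that
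\begin{enumerate}
\item $z_\phi = \psi(c_0)$, for an $\ell$-short relative cycle $c_0$ representing $\phi \in H_2(M,U)$;
\item $\str(z_\phi)$ represents the image of $\phi$ in $H_2(M,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift each face $\Delta$ to a face of some $\sigma_i$. We will fill it with triangles of diameter at most $3$ whose vertices are marked points.

The inscribed circle of $\Delta$ touches its sides at three points, which are at distance less than $1$ from each other. On each side, choose a marked point within distance $1$ of the point of tangency. These span our first triangle.

Now consider a vertex $\xi$ of $\Delta$ and the two sides that meet there. Define the \emph{height} of a point on either side to be its signed distance from the point of tangency, measured towards $\xi$. Points on the two sides with equal non-negative heights are at distance less than $1$, by convexity of the distance function. Let $u_0, u_1, \dots$ and $u_0', u_1', \dots$ be the consecutive marked points on these sides, starting at the chosen ones and heading towards $\xi$.

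We start with the pair $(u_0,u_0')$. Given a pair $(u_i,u_j')$, we replace its lower member by the next marked point, and we add the triangle spanned by the three points involved. Heights need only be compared with error less than $1$, and a point that has reached $\xi$ is not advanced. The heights in each pair differ by at most $2$ and are at least $-1$. It follows that the members of each pair are at distance at most $3$. So the triangles have diameter at most $3$. The process stops if $\xi$ is finite, and continues out along the cusp if $\xi$ is ideal.

Orient these triangles, for all three choices of $\xi$, so that their common edges cancel, and apply $\str$. The result is a locally finite chain supported in $\Delta$, whose boundary is the boundary of $\Delta$ subdivided at the marked points. Multiply by $a_\Delta$, sum over $\Delta$ and project to $M$. We obtain a locally finite cycle representing $\phi$. Let $c_0$ be the result of discarding the simplices that lie in $U$. It is $\ell$-short, since $3 \leq 2\ell$.

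Let $z_\phi$ be the sum of the active triangles, with the same coefficients. Then $z_\phi = \psi(c_0)$ by Lemma \ref{Lem:Maps}, which gives (1). The chains $c_0$ and $\str(z_\phi)$ differ by inactive triangles. These lie in $Y$, by (\ref{Eq:Deep}), which gives (2).

Finally, the points of tangency are within distance $N + O(1)$ of $o$. The active points on the edges of $\sigma_i$ are translates of candidates by words of length $O(N)$, so they are within polynomial distance of $o$. Hence only polynomially many triangles need be generated in order to find $z_\phi$.
\end{proof}

\section{The algorithm to compute the norm}
\label{Sec:Algorithm}

The algorithm required by Theorem \ref{Thm:Main} is as follows.
\begin{enumerate}
\item Compute $\ell$, $L$ and $\eta$ from $\eps$.
\item Apply {\sc Find active points}.
\item List the orbits of simplices in $\calK$, and write down the matrix of the boundary map $\calC_3 \rightarrow \calC_2$.
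\item Apply {\sc Subdivide the cycle} to obtain $z_\phi$.
\item Solve the linear program
\begin{equation}
\label{Eq:LP}
y = \min \left\{ \tfrac{1}{2} \, | z_\phi + \partial w | \ : \ w \in \calC_3 \right\},
\end{equation}
and output $y$.
\end{enumerate}
In Step (5), the absolute values are handled in the usual way, by introducing one extra variable and two inequalities for each basis element of $\calC_2$.

\begin{theorem}[The algorithm works]
\label{Thm:Works}
The output satisfies $x(\phi) \leq y \leq (1+\eps)x(\phi)$.
\end{theorem}

\begin{proof}
Let $w \in \calC_3$. By Lemmas \ref{Lem:Maps} and \ref{Lem:Reference}, $\str(z_\phi + \partial w)$ represents the image of $\phi$ in $H_2(M,Y)$. So Proposition \ref{Prop:Lower} gives
$$|z_\phi + \partial w| \geq \| \str(z_\phi + \partial w) \| \geq 2x(\phi).$$
This is the first inequality.

By Proposition \ref{Prop:Upper} and the choice of $\ell$, the class $\phi \in H_2(M,U)$ is represented by an $\ell$-short relative cycle $c$ with $\|c\| \leq 2(1+\eps)x(\phi)$. It is also represented by the $\ell$-short cycle $c_0$ from Lemma \ref{Lem:Reference}. By Lemma \ref{Lem:Short}, we have $c = c_0 + \partial c'$ in $C^\ell_2(M,U)$, for some $\ell$-short 3-chain $c'$. Applying $\psi$, we obtain $\psi(c) = z_\phi + \partial \psi(c')$. Therefore
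$$2y \leq |\psi(c)| \leq \|c\| \leq 2(1+\eps)x(\phi). \qedhere$$
\end{proof}

The surface, its finite covers and the cycle $c$ appear only in this proof. The covers may have enormous degree, but the algorithm never constructs them.

\section{The number of steps}
\label{Sec:Steps}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
In view of Theorem \ref{Thm:Works}, we only need to bound the running time. Steps (1)--(4) take polynomial time, as shown in Section \ref{Sec:Complex}.

To estimate the size of the linear program, recall that $e^L$ and $1/\eta$ are $(2/\eps)^{O(1)}$. There are $N^3 (2/\eps)^{O(1)}$ active orbits. By Lemma \ref{Lem:Count}, the list attached to each has $N^3 (2/\eps)^{O(1)}$ entries. So $\calC_2$ and $\calC_3$ have dimension at most $N^{12} (2/\eps)^{O(1)}$.

Each column of the boundary matrix has integer entries whose absolute values sum to at most $4$. The entries of $z_\phi$ are integers with polynomially many digits. In particular, the numerical approximations have been used only to decide which simplices to include, and the linear program itself has exact integer data. It can therefore be solved exactly in polynomial time \cite{GLS}.
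\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Exact}]
First run the algorithm with $\eps = 1$, and let $X$ be the integer part of the output. Then $x(\phi) \leq X \leq 2x(\phi)$. Now run it with $\eps = 1/(X+1)$. The new output $y$ satisfies $x(\phi) \leq y < x(\phi) + 1$. So $x(\phi)$ is the integer part of $y$.
\end{proof}

\section{Geometric ideal triangulations}
\label{Sec:Ideal}

To prove Theorem \ref{Thm:Ideal}, we must recover the shapes of the tetrahedra from the combinatorics. We use the variational principle of Casson and Rivin \cite{Rivin}, in the form given in \cite[Theorem 1.2]{FuterGueritaud}.

Let $\calT$ be an ideal triangulation, with $t$ tetrahedra, of an orientable 3-manifold with torus boundary components. Assign a non-negative angle to each pair of opposite edges in each tetrahedron. Require that the three angles in each tetrahedron sum to $\pi$, and that the angles around each edge sum to $2\pi$. These assignments form a compact polytope $A$, which is rational when angles are measured in units of $\pi$. Define
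$$\vol(\alpha) = \sum_{i=1}^{3t} \Lambda(\alpha_i), \qquad \text{where } \Lambda(u) = -\int_0^u \log|2 \sin s| \, ds.$$
This is a continuous concave function on $A$. Let $v_{\max}$ be its maximum.

\begin{theorem}[Casson--Rivin]
\label{Thm:CassonRivin}
A point of $A$ with all angles positive gives the dihedral angles of a complete hyperbolic structure if and only if it is a critical point of $\vol$ on $A$.
\end{theorem}

By concavity, such a critical point is a maximum. We need to know that points of nearly maximal volume are close to it.

\begin{lemma}[Nearly maximal points are close]
\label{Lem:Concave}
Let $\alpha, \alpha' \in A$ both have volume at least $v_{\max} - \delta$. Suppose that all angles of $\alpha$ are at least $\theta > 0$, and that $\delta \leq \theta^3/1000$. Then
$$\|\alpha - \alpha'\|_\infty \leq (128 \, \delta/\theta)^{1/2} < \theta/2.$$
\end{lemma}

\begin{proof}
Consider one tetrahedron with angles $u_1,u_2,u_3 \geq \theta/2$, and vary these at rates $a_1,a_2,a_3$ that sum to zero. The second derivative of its volume is $-\sum a_i^2 \cot u_i$. As a quadratic form in $(a_1,a_2)$, the sum $\sum a_i^2 \cot u_i$ is positive definite, with determinant
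$$\cot u_1 \cot u_2 + \cot u_2 \cot u_3 + \cot u_3 \cot u_1 = 1$$
and trace at most $8/\theta$. So it is at least $\theta(a_1^2 + a_2^2)/8 \geq \theta \max_i a_i^2/16$.

Let $r = \min\{ \theta/2, \|\alpha - \alpha'\|_\infty \}$. Consider the segment that starts at $\alpha$, heads towards $\alpha'$ and has length $r$ in the supremum norm. All angles along it are at least $\theta/2$. By concavity, its endpoints have volume at least $v_{\max} - \delta$. By the above estimate, its midpoint has volume at least $v_{\max} - \delta + \theta r^2/128$. Hence $r^2 \leq 128\delta/\theta < \theta^2/4$. In particular, $r = \|\alpha - \alpha'\|_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Ideal}]
The function $\Lambda$ can be evaluated to $k$ binary places in time polynomial in $k$. So the ellipsoid method \cite[Chapter 4]{GLS} finds a point of $A$ with volume at least $v_{\max} - \delta$, in time polynomial in $t$ and $\log(1/\delta)$.

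For $j = 1, 2, \dots$, we find such a point $\alpha^j$ with $\delta = 2^{-3j}/1000$, and we test whether all its angles are at least $2^{-j}$. (Angles are rational multiples of $\pi$, and the test may be allowed to fail for angles less than $2^{1-j}$.) If the test succeeds, then by Lemma \ref{Lem:Concave}, the volume is maximised at a point with all angles at least $2^{-j-1}$. By Theorem \ref{Thm:CassonRivin}, this point gives the complete hyperbolic structure. Conversely, when $\calT$ is geometric with smallest angle $\theta$, Lemma \ref{Lem:Concave} shows that the test succeeds once $2^{-j} \leq \theta/4$. Thus in time polynomial in $t$ and $\log(\pi/\theta)$, we obtain a lower bound for $\theta$ that is correct to within a constant factor. After this, Lemma \ref{Lem:Concave} provides the dihedral angles to any number of places in polynomial time.

In the upper half-space model, each tetrahedron can be placed with vertices $0$, $1$, $\infty$ and $z$. By the sine rule, $|z|$ and $|1-z|$ lie between $\sin\theta$ and $1/\sin\theta$. So its edges all pass within distance $O(\log(\pi/\theta))$ of the point at height $1$ above $0$. The isometries that match up the faces of these tetrahedra move that point a distance $O(\log(\pi/\theta))$. Developing along a maximal tree in the dual graph, we obtain a geodesic triangulation of size $N = O(t \log(\pi/\theta))$. Its co-ordinates can be computed to $k$ places in time polynomial in $N$ and $k$. We now apply Corollary \ref{Cor:Exact}.
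\end{proof}

The test in this proof certifies that $\calT$ is geometric. So if the algorithm is given some other ideal triangulation, it cannot produce an incorrect answer.

\begin{proof}[Proof of Corollary \ref{Cor:Genus}]
The group $H_2(\overline M, \partial \overline M; \ZZ)$ is infinite cyclic. A 2-cycle representing a generator $\phi$ can be found in polynomial time by integer linear algebra. If $g$ is the genus of $K$, then $x(\phi) = 2g-1$. Seifert's algorithm gives $2g - 1 \leq c$. So the result follows from Theorem \ref{Thm:Ideal}.
\end{proof}

\section{Minimising over classes, and the norm ball}
\label{Sec:ManyClasses}

\begin{proof}[Proof of Theorem \ref{Thm:ManyClasses}]
For (1), set $\eps = 1/(k+1)$. The complex $\calC$ does not depend on the homology class, and the cycle in Lemma \ref{Lem:Reference} depends linearly on the input cycle. We ask whether there are integers $n_1, \dots, n_b$ and a chain $w \in \calC_3$ such that
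$$\tfrac{1}{2} \, \Big| z_{\phi_0} + \sum_{i=1}^b n_i z_{\phi_i} + \partial w \Big| \leq k + \frac{k}{k+1}.$$
By Theorem \ref{Thm:Works}, this has a solution if some class in the coset has norm at most $k$. It has no solution if all these classes have norm at least $k+1$. It is a mixed integer linear program with a fixed number of integer variables. So it can be decided in polynomial time, by Lenstra's theorem \cite{Lenstra}.

For (2), let $X = \max_i x(\phi_i)$, which we compute using Corollary \ref{Cor:Exact}. As $M$ is hyperbolic, $x$ is a norm. By \cite{Thurston:Norm}, its dual unit ball $P$ is a polytope with integral vertices. In the co-ordinates dual to the $\phi_i$, these lie in $[-X,X]^b$. So by Cramer's rule, each facet of $P$ has an integral normal vector with entries of absolute value at most $b!\,(2X)^b$. Hence $P$ is defined by the inequalities $e(\phi) \leq x(\phi)$, where $\phi$ runs over the integral vectors satisfying this bound. For fixed $b$, there are polynomially many such $\phi$, and their norms are polynomially bounded. We compute these norms using Corollary \ref{Cor:Exact}. This determines $P$, and hence its polar, which is the unit ball of $x$.
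\end{proof}

Finally, we justify the claim about knots made in Section \ref{Sec:Intro}. Let $K$ be a null-homologous knot, with hyperbolic complement, in a closed orientable 3-manifold $Q$. The classes of its Seifert surfaces lie in the coset of classes whose boundary is the longitude. This is a coset of a subgroup of rank $b_1(Q)$, and it can be found by integer linear algebra once the meridian is specified. Given a norm-minimising surface in this coset, we may join oppositely oriented boundary curves by annuli and then discard closed components. This gives a Seifert surface, without increasing $\chi_-$. So the least norm in the coset is $2g-1$, where $g$ is the genus of $K$, and Theorem \ref{Thm:ManyClasses}(1) applies.

\end{document}
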